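\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\medskip\refstepcounter{thm}
\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{ex}{\medskip\refstepcounter{thm}
\noindent{\bf Example \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof.\ }}{\hfill$\square$\medskip}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\tr{\mathop{\rm tr}}
\def\diag{\mathop{\rm diag}}
\def\sind{\mathop{\text{\rm s-ind}}}
\def\lind{\mathop{\text{\rm l-ind}}}
\def\SU{{\rm SU}}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\d{{\rm d}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\Si{\Sigma}
\def\De{\Delta}
\def\Th{\Theta}
\def\Up{\Upsilon}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ka{\kappa}
\def\la{\lambda}
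\def\si{\sigma}
\def\ze{\zeta}
\def\ts{\textstyle}
\begin{document}
\title{The classification of stable special\\ Lagrangian cones in $\C^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

{\it Special Lagrangian cones (SL cones)} in $\C^3$ are the local
models for singularities of special Lagrangian 3-folds in Calabi--Yau
3-folds. There are a great many of them. Those whose link is a torus
come in families of arbitrarily large dimension \cite{CaMc}, and links
of higher genus have been constructed by Haskins and Kapouleas
\cite{HaKa} and by Heller, Pedit and Ouyang \cite{HPO}.

Joyce \cite{Joyc2} showed that a singular point with cone $C$
contributes a space of obstructions to deforming an SL 3-fold. Its
dimension is the {\it stability index} $\sind(C)$, and $C$ is called
{\it stable} if $\sind(C)=0$. His approach to counting SL homology
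spheres and to the SYZ Conjecture \cite{Joyc1,Joyc3} depends on knowing
which singularities are common in generic families; see also Li
\cite[Question~9]{Li}. So one would like to know all the stable cones.
Joyce found one in $\C^3$, the Harvey--Lawson $T^2$-cone $C_{\rm HL}$.

We shall prove that there are no others: {\it every stable SL cone in
$\C^3$ with an isolated singularity is unitarily equivalent to
$C_{\rm HL}$}. This is Theorem \ref{main2}. It follows from a stronger
result, Theorem \ref{main1}, on the {\it Legendrian index}, which is the
Morse index of area under Legendrian variations. We show that a compact,
connected, immersed minimal Legendrian surface in ${\cal S}^5$ has
Legendrian index at least 7, unless it is a great sphere (index 3) or
the Clifford torus (index 6). No assumption is made on genus, area or
symmetry. It follows that, even if the cones are allowed to vary in
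families, the only conical singularities with zero obstruction space are
$C_{\rm HL}$ and pairs of transverse planes.

The closest earlier work is by Haskins \cite[Th.~A]{Hask}, who proved
these results when the link is a {\it torus}. Using an argument of
Joyce, he deduced a classification of the rigid cones in singularities
of index one. Urbano \cite{Urba} had proved an analogue for minimal
Lagrangian tori in $\mathbb{CP}^2$. As far as we know, the existence of
stable cones of genus at least two has remained open. Bera \cite{Bera}
determined the SL cones of least stability index as {\it associative}
cones in $\R^7$. That index contains the genus as a summand, whereas
Joyce's does not. In higher dimensions, Ohnita \cite{Ohni} found stable
cones in $\C^6,\C^9,\C^{15}$ and $\C^{27}$.

Our proof makes no use of the genus. Stability says that the Laplacian
of the link $\Si$ has a spectral gap, and we test this gap on quadratic
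polynomials. The resulting inequalities involve the second and third
moments $K,T$ of $\Si$ in $\C^3$. Quadratic test functions on minimal
submanifolds were used by Ros \cite{Ros}. The idea of playing a spectral
gap against identities for triple products of eigenfunctions comes from
the {\it spectral bootstrap} of Bonifacio and Hinterbichler \cite{BoHi}
and Kravchuk, Maz\'a\v c and Pal \cite{KMP}. What is special here is that
the Gauss map of $\Si$ is a symmetric $3\times3$ matrix whose adjugate
is its complex conjugate. This yields two further inequalities, one of
which is sharp for the Clifford torus.

Section \ref{s2} introduces SL cones and the moments of their links.
In \S\ref{s3} we prove the two inequalities, which hold without any
stability hypothesis except in one place, where we need the first
eigenvalue to be 2. Section \ref{s4} brings in the spectral gap and
settles the case $K=0$. In \S\ref{s5} we rule out $K\ne0$, by estimates
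which are elementary but involve some arithmetic. The main results
are collected in \S\ref{s6}.

\section{SL cones and their links}
\label{s2}

We recall the two indices in \S\ref{s21}, and then discuss the Gauss map
and the moments of a link in \S\ref{s22} and \S\ref{s23}. Background may
be found in \cite{HaLa,Hask,Joyc2}.

\subsection{The stability index}
\label{s21}

Let $C$ be an SL cone in $\C^3$ with an isolated singularity at 0. Its
{\it link} $\Si=C\cap{\cal S}^5$ is a compact minimal Legendrian
surface, possibly disconnected. Write $\De$ for the nonnegative
Laplacian on $\Si$.

\begin{dfn} The {\it Legendrian index} $\lind(\Si)$ is the number of
eigenvalues of $\De$ in $(0,6)$, with multiplicity. Let $m_\Si(2)$ be the
multiplicity of the eigenvalue 6, and $G$ the subgroup of $\SU(3)$
preserving $C$. The {\it stability index} of \cite[Def.~3.6]{Joyc2} is
\begin{equation}
\sind(C)=\bigl(\lind(\Si)-6\bigr)+\bigl(m_\Si(2)-8+\dim G\bigr).
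\label{sind}
\end{equation}
Both brackets are nonnegative, by \cite[Prop.~3.5]{Joyc2}.
\end{dfn}

\begin{ex} On a great sphere the first eigenvalues are $0,2,6$, with
multiplicities $1,3,5$. The {\it Clifford torus} is
\[
\bigl\{z\in\C^3:|z_1|^2=|z_2|^2=|z_3|^2=\tfrac13,\ z_1z_2z_3>0\bigr\},
\]
and its cone is $C_{\rm HL}$. It is flat, with eigenvalues
$2(i^2-ij+j^2)$ for $i,j\in\mathbb Z$. These begin $0,2,6$ with
multiplicities $1,6,6$. As $\dim G=2$, the cone $C_{\rm HL}$ is stable.
\label{ex}
\end{ex}

\subsection{The Gauss map}
\label{s22}

From here until \S\ref{s6}, let $z:\Si\to{\cal S}^5\subset\C^3$ be a
minimal Legendrian immersion of a compact, connected surface, which is
{\it not totally geodesic}. We write $\int$ for the {\it mean value}
over $\Si$, so that $\int1=1$.

If $e_1,e_2$ is a local orthonormal frame and $e_0=z$, then
$U=(e_0,e_1,e_2)$ is a unitary matrix. The Gauss formula reads
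\begin{equation}
\ts\partial_{e_\al}e_\be=\nabla_{e_\al}e_\be-\de_{\al\be}z
+i\sum_\nu\chi_{\al\be\nu}e_\nu,\qquad \al,\be,\nu\in\{1,2\}.
\label{gauss}
\end{equation}
Here $\chi$ is symmetric and trace-free, and is locally the real part of
a holomorphic cubic differential. In particular
$|\chi(v,\cdot,\cdot)|^2=\frac12|\chi|^2|v|^2$.

\begin{lem} No nonzero real linear function on $\C^3$ vanishes on $\Si$.
\label{full}
\end{lem}

\begin{proof} This is well known. Otherwise the cone has a constant unit
normal $\nu$, and the projection $v$ of $i\nu$ to $T\Si$ satisfies
$\chi(v,\cdot,\cdot)=0$ by \eqref{gauss}. As $v\ne0$ except where
$z=\pm i\nu$, this forces $\chi\equiv0$.
\end{proof}

Let $\cal V$ be the space of complex symmetric $3\times3$ matrices, with
$S\cdot S'=\sum S_{ij}S'_{ij}$ and $|S|^2=S\cdot\bar S$. Write $S^\#$ for
the adjugate of $S$, and $S\times S'$ for the symmetric bilinear product
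with $S\times S=S^\#$. We have
\begin{equation}
|S^\#|\le|S|^2/\sqrt3\quad\text{and}\quad
|S^\#_{11}|\le\ts\frac12\sum_j\bigl(|S_{2j}|^2+|S_{3j}|^2\bigr).
\label{adj}
\end{equation}
The first follows by using singular values, and the second is immediate.

\begin{dfn} Define $W,B:\Si\to\cal V$ by $W=zz^T$ and $B=UU^T$. We call
$B$ the {\it Gauss map}. It is unitary and independent of the frame, and
$B\bar z=z$. Minimality means that $\det B$ is constant. Multiplying $z$
by a phase, we suppose that $\det B=1$.
\end{dfn}

Calculating in the frame $U$ gives
\begin{gather}
B^\#=\bar B,\qquad W^\#=0,\qquad 2B\times W=\bar B-\bar W,
\label{alg}\\
\De z=2z,\quad \langle\d z_i,\d z_j\rangle=B_{ij}-W_{ij},\quad
\langle\d z_i,\d\bar z_j\rangle=\de_{ij}-z_i\bar z_j,
\label{grad}
\end{gather}
where $\langle\,,\rangle$ is complex bilinear. For $X$ a trace-free
Hermitian matrix, let $\mu_X=\bar z^TXz$. Then \eqref{grad} implies that
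\begin{equation}
2B=(6-\De)W\quad\text{and}\quad\De\mu_X=6\mu_X.
\label{lap}
\end{equation}
The second equation is the harmonicity of moment maps,
\cite[Lem.~3.4]{Joyc2}.

\subsection{Moments}
\label{s23}

\begin{dfn} Define $K=\int B$ and $T_{ijl}=\int z_iz_jz_l$. Let
$T_l\in\cal V$ have entries $T_{ijl}$, and put
$N=6|T|^2=6\sum|T_{ijl}|^2$. By Takagi's factorization, after applying an
element of $\SU(3)$ we may suppose that
\[
K={\rm e}^{i\psi}\diag(k_1,k_2,k_3),\qquad
k_1\ge k_2\ge k_3\ge0,\qquad|\psi|\le\pi/3.
\]
We have $k_1<1$, since otherwise $B_{11}\equiv{\rm e}^{i\psi}$, so that
$z_1\equiv{\rm e}^{i\psi}\bar z_1$, contradicting Lemma \ref{full}. Set
\[
g_i=1-k_i^2,\quad \ka^2=\tfrac13(k_1^2+k_2^2+k_3^2),\quad
\ga=1-\ka^2,\quad \de=\Re\det K,
\]
with $\ka\ge0$. Note that $\de\le\ka^3\le\ka^2$.
\end{dfn}

Eigenspaces with distinct eigenvalues are orthogonal. So \eqref{grad}
and \eqref{lap} give $\int z=0$, $\int z_i\bar z_j=\frac13\de_{ij}$, and
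\begin{equation}
\ts\int W=\frac13K,\quad \int W\bar z_l=\int B\bar z_l=0,\quad
\int Bz_l=2T_l,\quad \int B\mu_X=0.
\label{mom}
\end{equation}

\begin{lem} We have $\int W\mu_X=\frac1{15}(XK+KX^T)$. If $f_\mu$ is the
orthogonal projection of a function $f$ to the span of the $\mu_X$, then
\[
\ts\int|f_\mu|^2\ge\frac{15}2\sum_X\bigl|\int f\mu_X\bigr|^2,
\]
summing over an orthonormal basis of trace-free Hermitian matrices.
\label{mu}
\end{lem}

\begin{proof} By \eqref{grad}, $\langle\d z,\d\mu_X\rangle=
Xz+BX^T\bar z-2\mu_Xz$. Hence \eqref{mom} gives
\[
\ts6\int W\mu_X=\int\langle\d W,\d\mu_X\rangle
=\frac23(XK+KX^T)-4\int W\mu_X.
\]
Also $|\d\mu_X|^2\le4(|Xz|^2-\mu_X^2)$, which integrates to
$\int\mu_X^2\le\frac2{15}|X|^2$. The last part follows by
Cauchy--Schwarz, applied to $\Re f$ and $\Im f$.
\end{proof}

\section{Two inequalities for the moments}
\label{s3}

We now exploit the equation $B^\#=\bar B$ in two ways. The first, in
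\S\ref{s31}, is effective when $\Si$ is close on average to a great
sphere. The second, in \S\ref{s32}, is sharp for the Clifford torus.
Section \ref{s33} supplies the algebra needed to apply it.

\subsection{An inequality from Lorentzian geometry}
\label{s31}

\begin{prop} $N\le3-|K|^2+2\Re\tr(K^\#-K)$.
\label{lorentz}
\end{prop}

\begin{proof} For $S=R+iY\in\cal V$ with $R,Y$ real, let $R^\circ$ be the
trace-free part of $R$. Then
\[
3-|S|^2+2\Re\tr(S^\#-S)=\tfrac13(3-\tr R)^2-2|R^\circ|^2-(\tr Y)^2.
\]
This is the Lorentzian square of
\[
v(S)=\bigl((3-\tr R)/\sqrt3,\ \sqrt2R^\circ,\ \tr Y\bigr)\in\R^{1,6},
\]
which is an affine function of $S$. By \eqref{alg}, $v(B)$ lies in the
closed future null cone.

Write $v(B)=(v_0,{\bf v})$ in any time-oriented Lorentz frame, so that
$|{\bf v}|=v_0$. Put $V_0=\int v_0$ and $M=\int{\bf v}z^T$. Since
$\int v_0\mu_X=0$ by \eqref{mom}, we have
\[
\ts|M|^2=\int{\bf v}\cdot\bar Mz\le\int v_0|\bar Mz|
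\le\bigl(V_0\int v_0|\bar Mz|^2\bigr)^{1/2}=V_0|M|/\sqrt3.
\]
Thus $|M|^2\le\frac13V_0^2$. The quantity $|M|^2-|\int v_0z|^2$ is
independent of the frame. As $\int(\Re B)z_l=T_l$ and
$\int(\Im B)z_l=-iT_l$, it equals
\[
\ts\sum_l\bigl(2|T_l^\circ|^2+|\tr T_l|^2-\frac13|\tr T_l|^2\bigr)=2|T|^2.
\]
So $N\le V_0^2$ in every frame. The infimum of $V_0^2$ over all frames is
the Lorentzian square of $\int v(B)=v(K)$.
\end{proof}

\subsection{An inequality for holomorphic cubics}
\label{s32}

Let $P$ be a symmetric complex trilinear form on $\C^3$. Define
$P(z)\in\cal V$ by $P(z)_{ij}=\sum_lP_{ijl}z_l$, and write
$P\cdot T=\sum P_{ijl}T_{ijl}$.

\begin{dfn} For $A:\Si\to\cal V$, define
\[
\ts{\cal D}(A)=\int\bigl(|A|^2+2\Re A^\#\cdot\bar B\bigr)
-\bigl(\Re\int A\cdot B\bigr)^2.
\]
By \eqref{mom}, for $P$ as above and constant $S\in\cal V$ we have
\begin{align}
{\cal D}(P(z))&=\ts\frac13|P|^2+2\Re\int P(z)^\#\cdot\bar B
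-4(\Re P\cdot T)^2,\label{DP}\\
{\cal D}(S)&=|S|^2+2\Re S^\#\cdot\bar K-(\Re S\cdot K)^2,\label{DS}\\
{\cal D}(P(z)+S)&={\cal D}(P(z))+{\cal D}(S)
-4(\Re P\cdot T)(\Re S\cdot K).\label{DPS}
\end{align}
\end{dfn}

\begin{prop} Suppose the first nonzero eigenvalue of $\De$ is $2$. Then
\begin{itemize}
\item[{\rm(a)}] ${\cal D}(S)\ge-\frac13(\Im S\cdot K)^2$.
\item[{\rm(b)}] If $P\cdot T$ is real then ${\cal D}(P(z))\ge0$, with
equality only if $U^TP(z)U$ is real at every point.
\item[{\rm(c)}] If $P\cdot T$ and $S\cdot K$ are real then
${\cal D}(P(z))\,{\cal D}(S)\ge\frac72(P\cdot T)^2(S\cdot K)^2$.
\end{itemize}
\label{cubic}
\end{prop}

\begin{proof} Let $A=P(z)+S$ and write $U^TAU=R+iY$. Then
$\tr(R+iY)=A\cdot B$, and $\tr(R+iY)^\#=A^\#\cdot\bar B$ by \eqref{alg}.
Therefore
\[
|A|^2+2\Re A^\#\cdot\bar B=(\tr R)^2+2|Y|^2-(\tr Y)^2.
\]
Let $Y^\circ$ be the trace-free part of the block
$(Y_{\al\be})_{\al,\be=1,2}$. Discarding the variance of $\tr R$, we get
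\begin{equation}
\ts{\cal D}(A)\ge\int\bigl(3Y_{00}^2-2Y_{00}\tr Y
+4Y_{01}^2+4Y_{02}^2+2|Y^\circ|^2\bigr).
\label{DY}
\end{equation}
Put $p=\Im P(z,z,z)$ and $f=\Im(S\cdot W)$. By \eqref{grad},
\[
Y_{00}=p+f,\quad Y_{0\al}=\nabla_\al(\tfrac13p+\tfrac12f),\quad
\tr Y=(2-\tfrac16\De)p+(3-\tfrac12\De)f.
\]
Expand $p,f$ in an orthonormal basis of eigenfunctions, with
coefficients $p_j,f_j$ and eigenvalues $\la_j$. The right hand side of
\eqref{DY} becomes
\[
\ts2\int|Y^\circ|^2+\sum_j\bigl[(\frac79\la_j-1)p_j^2
+(2\la_j-3)(\frac43p_jf_j+f_j^2)\bigr].
\]
The constant terms of $p$ and $f$ are $\Im P\cdot T$ and
$\frac13\Im S\cdot K$, and all other $\la_j$ are at least 2. This proves
(a) and the inequality in (b). Equality in (b) forces $p=0$ and
$Y^\circ=0$, so that $Y=0$.

For (c), observe that $\frac87(\frac79\la-1)\ge\frac49(2\la-3)$. Hence
${\cal D}(P(z)+tS)+\frac17{\cal D}(P(z))\ge0$ for all $t\in\R$. Now take
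the discriminant, using \eqref{DPS}.
\end{proof}

\begin{cor} In the situation of Proposition \ref{cubic} we have
$k_1+k_2\le1+k_3$ and $g_3\le\frac32\ga$.
\label{triangle}
\end{cor}

\begin{proof} Take $S=\diag({\rm e}^{-i\psi},{\rm e}^{-i\psi},
-{\rm e}^{2i\psi})$, so that $S^\#=-\bar S$, and put
$m=\Re S\cdot K=k_1+k_2-k_3\cos3\psi$. Then $m\ge0$, and part (a) gives
\[
(m-1)(m+3)\le\tfrac13k_3^2\sin^23\psi\le k_3(1-\cos3\psi).
\]
So $m-1\le k_3(1-\cos3\psi)$, which is the first claim. As
$k_3\le k_2\le k_1\le1$, it implies $k_1^2+k_2^2\le1+k_3^2$. That is,
$g_3\le g_1+g_2$, which is the second.
\end{proof}

\subsection{A lemma on ternary cubics}
\label{s33}

Given $P$, let $P_l\in\cal V$ have entries $P_{ijl}$. Define a linear map
$\Th:\cal V\to\cal V$ by $\Th(S)=\sum_{l,m}S_{lm}\,P_l\times P_m$, so that
$P(z)^\#=\Th(W)$.

\begin{lem} If $|P|=1$ then $\frac12(\Th+\Th^*)$ has eigenvalues
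$\pm\theta_1,\pm\theta_2,\pm\theta_3$, where
$\theta_1\ge\theta_2\ge\theta_3\ge0$ satisfy $\theta_1^2\le\frac1{24}$ and
$2\theta_1+\theta_2\le\frac12$.
\label{theta}
\end{lem}

\begin{proof} By continuity we may take $P$ generic. Acting on $P$ by
${\rm SL}(3,\C)$ replaces $\Th$ by a conjugate, and brings $P$ to the
Hesse normal form $c(z_1^3+z_2^3+z_3^3)+6dz_1z_2z_3$. For this cubic
\[
\Th(S)_{11}=-d^2S_{11}+c^2S_{23},\qquad
\Th(S)_{23}=-cd\,S_{11}+d^2S_{23},
\]
and cyclically. So $\Th$ is diagonalizable with eigenvalues $\pm\la\ne0$,
each of multiplicity 3, where $\la^2=d^4-c^3d$.

Return to the original $P$. Split $\cal V$ into the $\la$-eigenspace and
its orthogonal complement, and take the singular value decomposition of
the off-diagonal block of $\Th$. This writes $\Th$ as an orthogonal sum
of three blocks
$\bigl(\begin{smallmatrix}\la&c_i\\0&-\la\end{smallmatrix}\bigr)$ with
$c_i\ge0$, and then $\theta_i^2=(\Re\la)^2+\frac14c_i^2$.

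Let $\Pi$ be the Hermitian matrix $(P_l\cdot\bar P_m)$, which has trace 1.
Expanding $(S\times S')_{ij}=\frac12\sum\epsilon_{ipq}\epsilon_{jrs}
S_{pr}S'_{qs}$ gives the Hilbert--Schmidt norm of $\Th$:
\[
\ts6|\la|^2+\sum_ic_i^2=\sum_{l,m}|P_l\times P_m|^2
=\frac14\bigl((\tr\Pi)^2-\tr\Pi^2\bigr)\le\frac16.
\]
Hence $\theta_1^2\le\frac1{24}$, and $(2\theta_1+\theta_2)^2\le
3(2\theta_1^2+\theta_2^2)\le9|\la|^2+\frac32\sum c_i^2\le\frac14$.
\end{proof}

\section{Consequences of the spectral gap}
\label{s4}

Throughout \S\ref{s4} and \S\ref{s5} we suppose that $\lind(\Si)\le6$. By
Lemma \ref{full}, this means that {\it every eigenfunction of $\De$ with
eigenvalue less than $6$ is the restriction of an affine function}. In
particular, Proposition \ref{cubic} applies.

\subsection{Decomposing the quadratic functions}
\label{s41}

Write $W=\frac13K+W'+W''$, where $W'$ is the component with eigenvalue 2.
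The functions $z_l$ and $\bar z_l-\bar K_{ll}z_l$ are an orthogonal basis
of this eigenspace, with squared norms $\frac13$ and $\frac13g_l$. So
\eqref{mom} gives
\begin{equation}
\ts W'=3\sum_lg_l^{-1}(\bar z_l-\bar K_{ll}z_l)\,T_l.
\label{W'}
\end{equation}
Because of the gap we may define $\Xi=(\frac12\De-3)^{1/2}W''$. By
\eqref{lap}, any real bilinear form $\be$ on $\cal V$ satisfies
\begin{equation}
\ts\int\be(W,B)=\frac13\be(K,K)+2\int\be(W',W')-\int\be(\Xi,\Xi).
\label{sum}
\end{equation}

\begin{dfn} Define real numbers
\begin{gather*}
\ts\xi_i=\sum_j\int|\Xi_{ij}|^2,\qquad \xi=\sum_i\xi_i,\qquad
\pi_{il}=6\sum_j|T_{ijl}|^2/(g_ig_l),\\
\ts\tau=2\int|W'|^2=6\sum_l|T_l|^2/g_l,\qquad
\ze_l=6g_l^{-1}\Re\sum_ik_i(T_l^\#)_{ii},\\
\ts\Up=\ka^2-\de+\sum_lk_l\ze_l.
\end{gather*}
By \eqref{adj} we have $|\ze_l|\le6\ka|T_l|^2/g_l$.
\end{dfn}

\begin{prop} The following hold.
\begin{itemize}
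\item[{\rm(a)}] $\sum_l\pi_{il}=\frac13+\xi_i/g_i\le\frac12$ for each $i$,
and $\tau=\ga+\xi$. In particular $T\ne0$.
\item[{\rm(b)}] $\Up\le\ka\xi$, and
$\Up\le\frac12\sum_i(k_1+k_2+k_3-k_i)\xi_i$.
\item[{\rm(c)}] $\xi\le\frac13\ga$, and $\Up\le\ka(\frac13\ga-\xi)$.
\item[{\rm(d)}] $2\int|S\cdot W'|^2\le\frac23\ga|S|^2$ for all
$S\in\cal V$.
\end{itemize}
\label{gap}
\end{prop}

\begin{proof} By \eqref{W'}, $2\sum_j\int|W'_{ij}|^2=g_i\sum_l\pi_{il}$.
Also $\sum_jW_{ij}\bar B_{ij}=|z_i|^2$. So \eqref{sum} gives
$\frac13=\frac13k_i^2+g_i\sum_l\pi_{il}-\xi_i$. Bessel's inequality for
the $i^{\rm th}$ row of $B=K+2W'+\cdots$ gives
$1\ge k_i^2+2g_i\sum_l\pi_{il}$. This proves (a).

Next, \eqref{W'} implies that $2\Re\int(W')^\#\cdot K=-\sum k_l\ze_l$, and
\eqref{alg} that $\int W\times B=\frac13\bar K$. Taking
$\be(S,S')=\Re(S\times S')\cdot K$ in \eqref{sum} yields
$\Up=-\Re\int\Xi^\#\cdot K$. Now (b) follows from \eqref{adj}.

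For (c), Bessel's inequality and Lemma \ref{mu} show that every
nonnegative real quadratic form $q$ on $\cal V$ satisfies
\[
\ts\int q(B+W)\ge\frac{16}9q(K)+9\int q(W')+\frac1{30}\sum_Xq(XK+KX^T).
\]
Using \eqref{alg}, the four quantities $\int q(B+W)$, $q(K)$,
$\int q(W')$ and $\sum_Xq(XK+KX^T)$ are
\begin{align*}
&6,\quad3\ka^2,\quad\tfrac12\tau,\quad20\ka^2
&&\text{for $q(S)=|S|^2$,}\\
&5\ka^2,\quad3\de,\quad-\tfrac12\ts\sum k_l\ze_l,\quad-10\de
&&\text{for $q(S)=\Re S^\#\cdot K$.}
\end{align*}
The form $|S|^2$ gives $\tau\le\frac43\ga$. The form
$\ka|S|^2-\Re S^\#\cdot K$ is nonnegative by \eqref{adj}, and gives
$\Up+\frac19(\ka^2-\de)\le\ka(\frac43\ga-\tau)$. This proves (c).

For (d), let $f=S\cdot W$ and $f'=S\cdot W'$. Then
$|\d f|^2=4(|Sz|^2-|f|^2)$, so the gap implies
\[
\ts10\int|f|^2-\frac43|S|^2=\int\bar f(6-\De)f
\le\frac23|S\cdot K|^2+4\int|f'|^2.
\]
On the other hand Lemma \ref{mu} gives
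\[
\ts\int|f|^2\ge\frac19|S\cdot K|^2+\int|f'|^2
+\frac2{15}\bigl(|KS|^2-\frac13|S\cdot K|^2\bigr).
\]
Combining these, $2\int|f'|^2\le\frac49(|S|^2-|KS|^2)\le\frac49g_3|S|^2$.
Now use Corollary \ref{triangle}.
\end{proof}

\subsection{The main inequality}
\label{s42}

We apply Proposition \ref{cubic} to the cubic $P=\bar T/|T|$ determined by
$\Si$ itself. Then $P\cdot T=|T|$ is real. With $\Th$ as in \S\ref{s33}, put
\begin{equation}
\ts\vartheta=\Re\Th(K)\cdot\bar K=N^{-1}\sum_lk_lg_l\ze_l.
\label{vth}
\end{equation}
Lemma \ref{theta} shows that $\vartheta\le3\ka^2/\sqrt{24}\le0.613\ka^2$.

\begin{prop} ${\cal D}(P(z))\le\frac23\bigl(\tau+\frac12\ka^2+\vartheta-N\bigr)$.
\label{key}
\end{prop}

\begin{proof} Let $S_i^\pm$ be orthonormal eigenvectors of
$\frac12(\Th+\Th^*)$ with eigenvalues $\pm\theta_i$, and put
$\omega_i=2\int|\bar S_i^+\cdot W'|^2+\int|\bar S_i^-\cdot\Xi|^2$. Then
\eqref{sum} gives
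\[
\ts\Re\int\Th(W)\cdot\bar B\le\frac13\vartheta+\sum_i\theta_i\omega_i.
\]
Clearly $\sum\omega_i\le\tau+\xi$. By Proposition \ref{gap}(a),(d), each
$\omega_i\le\frac23\ga+\xi\le\frac23(\tau+\xi)$. Hence
\[
\ts\sum_i\theta_i\omega_i\le\frac13(2\theta_1+\theta_2)(\tau+\xi)
\le\frac16(\tau+\xi).
\]
Substitute this in \eqref{DP}, and use $1+\xi=\tau+\ka^2$.
\end{proof}

This is already enough when $K$ vanishes.

\begin{prop} If $K=0$ then $z$ is an embedding, with image unitarily
equivalent to the Clifford torus.
\label{K0}
\end{prop}

\begin{proof} Here $\tau=N$ and $\ka=\vartheta=0$, so ${\cal D}(P(z))\le0$.
By Proposition \ref{cubic}(b), the matrix $R=U^TP(z)U$ is real. The
function $\rho=R_{00}=P(z,z,z)$ has mean $|T|>0$, and \eqref{gauss} gives
\[
\ts\frac13\nabla_\al\rho=R_{0\al},\qquad
\frac13\nabla^2_{\al\be}\rho=2R_{\al\be}-\rho\,\de_{\al\be}
+i\sum_\nu\chi_{\al\be\nu}R_{0\nu}.
\]
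The imaginary part says that $\chi(\nabla\rho,\cdot,\cdot)=0$. As $\chi$
has isolated zeroes, $\rho$ is constant. Thus $R_{0\al}=0$ and
$R_{\al\be}=\frac12\rho\,\de_{\al\be}$. Differentiating once more gives
$P(e_\al,e_\be,e_\nu)=-i\rho\chi_{\al\be\nu}$. Therefore
$1=|P|^2=\rho^2(\frac52+|\chi|^2)$, and $|\chi|$ is constant.

A nonzero holomorphic cubic differential of constant length is parallel,
and the metric is flat. The Gauss equation then gives $|\chi|^2=2$. In
suitable flat coordinates \eqref{gauss} has the same constant
coefficients as for the Clifford torus. So, up to a unitary
transformation, $z$ is a covering of that torus.

By Example \ref{ex}, the dual lattice of the Clifford torus is hexagonal
with shortest vectors of squared length 2. Every point of the plane lies
within squared distance $\frac23$ of it. A nontrivial cover has a strictly
larger dual lattice, and so an eigenvalue in $(0,\frac23]$. This is
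excluded by the gap.
\end{proof}

\section{The case $K\ne0$}
\label{s5}

We now suppose that $K\ne0$, and derive a contradiction. In \S\ref{s51}
we reduce our inequalities to ones involving two parameters $a,b$. The
ranges $b\le0.55$ and $b\ge0.55$ are treated in \S\ref{s52} and
\S\ref{s53}.

\subsection{Reduction to two parameters}
\label{s51}

\begin{dfn} Let $a=k_1>0$, and define $b\in[0,a]$ by
$b^2=\frac12(k_2^2+k_3^2)$. Put
\begin{gather*}
u=k_2+k_3,\quad w=k_2-k_3,\quad g=1-b^2,\quad H=a^2-b^2,\\
h=a-b,\quad x=\frac h{1-b}\in[0,1),\quad y_0=g+\tfrac13H,\quad
y=\frac N{g_1},\\
\ell_0=\frac{7b^2}{4(1+3b)},\quad
\ell=\frac{7b^2(1-a)}{4((1+a)^2-4b^2)}
=\frac{\ell_0(1-x)}{(1+x)\bigl(1+\frac h{1+3b}\bigr)}.
\end{gather*}
Define functions of a real variable $t$ by $\si(t)=\frac12t-\frac18t^2$ and
\[
\Phi(t)=\ell t^2+a^2\si(t)-b^2t+b^2(1-a)+\tfrac13(1-2b^2)H-\tfrac16H^2.
\]
\end{dfn}

We will often use the relations $\ka^2=b^2+\frac13H$,
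$y_0=\ga+\frac23H$, $u^2+w^2=4b^2$, $k_2^2\le b^2+bw$,
$H=2bh+h^2\le(1+b)h$ and $\ka k_2\le\frac23a^2+\frac13b^2$.

\begin{prop} We may write $y=y_0+\xi+s$ with $s=s'+s''$, where
\begin{equation}
\ts s'=\sum_i(1-g_1/g_i)\xi_i\ge0\quad\text{and}\quad
s''\ge(g_2-g_1)^2/(6g_1).
\label{ss}
\end{equation}
Furthermore
\begin{gather}
(1+\ell-\tfrac18a^2)\,y\le\tau+\tfrac12\ka^2+\vartheta,
\label{m1}\\
\Phi(y)+s(y-\ka k_2)\le\Up.
\label{m2}
\end{gather}
\end{prop}

\begin{proof} We have $N=\sum\pi_{il}g_ig_l$. Write
$g_ig_l=g_1(g_i+g_l-g_1)+(g_i-g_1)(g_l-g_1)$ and use Proposition
\ref{gap}(a). This gives the formula for $y$, with
$g_1s''=\sum\pi_{il}(g_i-g_1)(g_l-g_1)$. As $\pi$ is symmetric and
nonnegative with row sums in $[\frac13,\frac12]$, we have
$\sum_{i,l\ge2}\pi_{il}\ge\frac23-\frac12$. This proves \eqref{ss}.

Next, take
\[
S=\frac{{\rm e}^{-i\psi}}{1+a-2b^2}
\diag\bigl(a+a^2-2b^2,\ (1-a)k_2,\ (1-a)k_3\bigr),
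\]
and let $m=S\cdot K\in(0,1)$. The diagonal entries shown are nonnegative,
and $k_2k_3\cos3\psi\le b^2$. So \eqref{DS} gives ${\cal D}(S)\le m-m^2$.
Also $\frac78g_1m/(1-m)=\frac78a^2+\ell$. Propositions \ref{cubic}(c) and
\ref{key} give
\[
\bigl(1+\tfrac78m/(1-m)\bigr)N\le\tau+\tfrac12\ka^2+\vartheta,
\]
which is \eqref{m1}.

By \eqref{vth} and the bound on $\ze_l$,
\[
\ts N\vartheta-g_1\sum k_l\ze_l=\sum k_l(g_l-g_1)\ze_l
\le\ka k_2(N-g_1\tau).
\]
Now $y-\tau=\frac23H+s$ and $\de\le a(b^2-\frac12w^2)$. Also
\[
\tfrac23H\ka k_2\le\tfrac13H(\ka^2+k_2^2)
\le\tfrac23b^2H+\tfrac19H^2+\tfrac13Hbw
\le\tfrac23b^2H+\tfrac16H^2+\tfrac12aw^2.
\]
Together these show that
\[
y\vartheta\le\Up-b^2(1-a)-\tfrac13(1-2b^2)H+\tfrac16H^2+\ka k_2s.
\]
Multiplying \eqref{m1} by $y$ and substituting this gives \eqref{m2}.
\end{proof}

Twice below we compare explicit rational functions of $b$ with linear
ones. We do so from a table of values at points at most $0.05$ apart. If
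$f''\le M$ with $M\ge0$, then between adjacent points $f$ is at least its
linear interpolant minus $M/3200$.

\subsection{The range $b\le0.55$}
\label{s52}

By Proposition \ref{gap}(c), $y_0+\xi$ lies in the interval
$I=[y_0,y_0+\frac13\ga]$, which is contained in $[g,\frac{14}9g]$.

\medskip\noindent{\bf Case 1: $b\le0.1$.} Put $t=y_0+\xi=\tau+\frac23H$.
As $y\ge t$ and $\vartheta\le0.613\ka^2$, equation \eqref{m1} gives
\[
(\ell-\tfrac18a^2)t+0.295a^2-1.409b^2\le0.
\]
The convex function $\frac74(1-a)/(1+a)^2$ exceeds $1.61-3.3a$, as one sees
from its tangent at $a=0.15$. So $\ell\ge1.61b^2-0.33ab$. The left hand
side above is linear in $t\in[0.99,\frac{14}9]$. At the two endpoints it is
at least
\[
0.171a^2-0.327ab+0.184b^2\quad\text{and}\quad0.1a^2-0.52ab+1.09b^2.
\]
Both forms are positive definite, a contradiction.
\medskip

For the other two cases we first eliminate $s$ and $\xi$.

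\begin{lem} Suppose $b\le0.55$. Let $\eta=\frac76g$ and
$y_*=y_0+\frac16\ga=\eta+\frac5{18}H$. Then $\Phi(y_*)\le\frac16\ka\ga$.
\label{star}
\end{lem}

\begin{proof} As $\si$ is concave,
$\Phi(y)-\Phi(y-s)\ge s(a^2\si'(y)-b^2)$. But
\[
a^2\si'(y)-b^2+y-\ka k_2\ge\tfrac34y_0-\tfrac16a^2-\tfrac43b^2
\ge\tfrac34-\tfrac73b^2>0.
\]
So \eqref{m2} and Proposition \ref{gap}(b),(c) give
$\Phi(y_0+\xi)\le\Up\le\frac16\ka\ga-\ka|\xi-\frac16\ga|$. It remains to
show that $|\Phi'|\le\ka$ on $I$. There $0\le\si'\le\frac13$, so
\[
-\ka\le-b^2\le\Phi'\le\frac a3+b\Bigl(\frac{49b}{9(1+3b)}-b\Bigr)
\le\frac{a+2b}3\le\ka,
\]
as required.
\end{proof}

Define functions of $b$ by
\[
R_0=b^2(1-b-\tfrac12\eta-\tfrac18\eta^2),\quad R_1=\ell_0\eta^2,\quad
q=\si(\eta)+\tfrac13-\tfrac{17}{18}b^2.
\]
Then
\begin{equation}
\Phi(y_*)=\ell y_*^2+a^2\bigl(\si(y_*)-\si(\eta)\bigr)
+R_0-b^2h+qH-\tfrac16H^2.
\label{exp}
\end{equation}

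\noindent{\bf Case 2: $0.1\le b\le0.45$.} We have $\si(y_*)\ge\si(\eta)$
and $\ell y_*^2\ge R_1(1-2x-\frac h{1+3b}+x^2)$. Since $\ka-\ka^3$ is
concave and $\ka\le b+h/\sqrt3$, we also have
$\frac16\ka\ga\le\frac16bg+\frac1{10}(1-3b^2)h$. So \eqref{exp} gives
$\Phi(y_*)-\frac16\ka\ga\ge p_0-p_1h+p_2h^2$, where
\begin{gather*}
p_0=R_0+R_1-\tfrac16bg,\qquad
p_2=q-\tfrac16(1+b)^2+R_1/(1-b)^2,\\
p_1=R_1\bigl(\tfrac2{1-b}+\tfrac1{1+3b}\bigr)+b^2-2bq+\tfrac1{10}(1-3b^2).
\end{gather*}
Differentiation shows that $p_0''$, $-p_1''$ and $p_2''$ are at most 3 on
$[0.1,0.45]$. So Table \ref{t1} implies that
\[
p_0\ge\tfrac16(b-0.09),\qquad p_1\le0.9(b-0.08),\qquad p_2\ge\tfrac12.
\]
The inequality $0.81(b-0.08)^2<\frac13(b-0.09)$ holds at both endpoints,
and so throughout by convexity. Hence $p_0-p_1h+p_2h^2>0$, contradicting
Lemma \ref{star}.

\begin{table}[htb]
\centering\small
\begin{tabular}{|c|cccccccc|}\hline
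$b$&0.10&0.15&0.20&0.25&0.30&0.35&0.40&0.45\\ \hline
$p_0$&0.0030&0.0135&0.0262&0.0391&0.0505&0.0593&0.0646&0.0660\\
$p_1$&0.0138&0.0073&0.0200&0.0500&0.0962&0.1575&0.2333&0.3228\\
$p_2$&0.5551&0.5482&0.5445&0.5441&0.5473&0.5542&0.5650&0.5802\\ \hline
\end{tabular}
\caption{Values of $p_0,p_1,p_2$, to four decimal places}
\label{t1}
\end{table}

\noindent{\bf Case 3: $0.45\le b\le0.55$.} Here
$(y_*/\eta)^2\ge1+\frac{20bh}{21g}\ge1+\frac h{1+3b}$, so
$\ell y_*^2\ge R_1\frac{1-x}{1+x}$. Since $y_*+\eta\le\frac{47}{18}g$, we
have $\si(y_*)-\si(\eta)\ge0.066H$. Also
$\frac16(\ka-\ka^3)\le0.06416$. Writing $\tilde q=q+0.066b^2$, equation
\eqref{exp} gives
\begin{align*}
\Phi(y_*)-\tfrac16\ka\ga\ge{}&(R_0-0.06416)+R_1\tfrac{1-x}{1+x}
+b(1-b)(2\tilde q-b)\,x\\
&+(1-b)^2\bigl(\tilde q-0.1007(1+b)^2\bigr)x^2.
\end{align*}
The first, third and fourth coefficients decrease with $b$. Their values
at $b=0.55$ exceed $-0.0762$, $0.0577$ and $0.0303$. The function $R_1$ is
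log-concave and exceeds $0.13$ at both endpoints. Finally
$\frac{1-x}{1+x}\ge0.68-0.72x$, by taking the tangent at $x=\frac23$. Hence
\[
\Phi(y_*)-\tfrac16\ka\ga\ge0.0122-0.0359x+0.0303x^2>0,
\]
again contradicting Lemma \ref{star}.

\subsection{The range $b\ge0.55$}
\label{s53}

Now suppose $b\ge0.55$. This is where Proposition \ref{lorentz} is needed.
By Corollary \ref{triangle} we have $w\le1-a\le0.45$, so that
$u^2=4b^2-w^2\ge1$. Define
\[
y_1=\frac{3+a-4b}{1+a},\quad\text{and note that}\quad y_1\le2(1-b)<1.
\]

\begin{lem} We have $y\le y_1-aw^2/g_1$, $b\le\sqrt3-1$ and
$b\le\frac34-\frac16x$.
\label{region}
\end{lem}

\begin{proof} Since $|\psi|\le\pi/3$ we have
$1-\cos2\psi\ge3(1-\cos\psi)$. Also
$3\sum_{i<j}k_ik_j\ge3au\ge a+u$. So the bound in Proposition
\ref{lorentz} is largest when $\psi=0$, and
\[
N\le(1-a)(3+a-2u)-w^2.
\]
The first claim follows, as $4b-2u=2w^2/(2b+u)\le w^2$.

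In particular $y_0\le y_1$. For fixed $b$ the difference $y_0-y_1$
increases with $a\in[b,1]$, since $a(1+a)^2\ge3(2a-1)$. Putting $a=b$
gives $(1+b)^2\le3$. For the last claim, write
\[
3y_0/y_1=\bigl(2-(1-b)\tfrac{(1+x)(3-x)}{3+x}\bigr)
\bigl(2-(1-b)(1-x)\bigr).
\]
The fraction is at most $8-4\sqrt3<1.072$. If $1-b\le\frac14+\frac16x$,
this gives $3y_0/y_1\ge3.031-0.169x+0.243x^2>3$, which is impossible.
\end{proof}

\begin{lem} $\Phi(y_1)-b(y_1-y_0)+\frac16H^2\le0.0013$.
\label{top}
\end{lem}

\begin{proof} As $a+k_i\ge u\ge1\ge g_i$, we have
$s'\ge\sum(a-k_i)\xi_i$. So the second inequality of Proposition
\ref{gap}(b) gives $\Up\le b\xi+\frac12s'$. Also
$y-\ka k_2+b\ge\frac23-\frac53b^2+b\ge\frac12$, because $b\le\sqrt3-1$.
Substituting $\xi=y-y_0-s$, we deduce from \eqref{m2} that
\[
\Phi(y)-b(y-y_0)+\tfrac12s''\le0.
\]
For $t\in[y_0,y_1]$ we have $2\ell t\le\frac43b^2(1-x)$ and
$\si'(t)\le\frac14(1+b^2)$, and $a^2\le(1-x)b^2+x$. Hence
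\[
\Phi'(t)-b\le(1-x)(\tfrac7{12}b^2+\tfrac14b^4-b)
+x(\tfrac14-\tfrac34b^2-b)\le-\tfrac13.
\]
So Lemma \ref{region} and \eqref{ss} give
\[
\Phi(y_1)-b(y_1-y_0)
+g_1^{-1}\bigl(\tfrac13aw^2+\tfrac1{12}(g_2-g_1)^2\bigr)\le0.
\]
Now $H\le(g_2-g_1)+bw$. By Cauchy--Schwarz the last bracket is at least
$H^2/(12+3b)\ge H^2/14.2$. It remains to bound
$H^2(\frac16-\frac1{14.2g_1})$. This is positive only if $g_1>0.4225$, and
as $H\le0.6975-g_1$ it is then at most
$\frac4{27}(0.275)^3/(6\cdot0.4225)<0.0013$.
\end{proof}

We finish by contradicting Lemma \ref{top}. Let $\upsilon=3(1-b)/(1+b)$,
which is the value of $y_1$ when $a=b$. Then
$0\le y_1-\upsilon\le2(2b-1)h/(1+b)^2$, and $\si'\ge\frac12b$ on
$[\upsilon,y_1]$. Also $\ell\ge\ell_0\phi(x)$, where
\[
\phi(x)=\frac{1-x}{(1+x)(1+0.17x)}.
\]
Putting $r=\si(\upsilon)+\frac13(1+b-2b^2)$, it follows that
\begin{equation}
\Phi(y_1)-b(y_1-y_0)+\tfrac16H^2\ge Q_0+Q_1\phi(x)+Q_2x+Q_3x^2,
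\label{QQ}
\end{equation}
where
\begin{gather*}
Q_0=b^2\si(\upsilon)-2b(1-b)^2,\qquad Q_1=\ell_0\upsilon^2,\qquad
Q_3=(1-b)^2r,\\
Q_2=(1-b)\Bigl(2br-b^2-\frac{(2b-1)(2b+2b^2-b^3)}{(1+b)^2}\Bigr).
\end{gather*}

\begin{table}[htb]
\centering\small
\begin{tabular}{|c|rrrrr|}\hline
$b$&0.55&0.60&0.65&0.70&$\sqrt3-1$\\ \hline
$Q_0$&$-0.11970$&$-0.08231$&$-0.04621$&$-0.01346$&0.00481\\
$Q_1$&0.15154&0.12656&0.10150&0.07753&0.06320\\
$Q_2$&0.15961&0.08980&0.02382&$-0.03432$&$-0.06564$\\
$Q_3$&0.13277&0.09568&0.06565&0.04227&0.03053\\ \hline
\end{tabular}
\caption{Values of $Q_0,\ldots,Q_3$, to five decimal places}
\label{t2}
\end{table}

On $[0.55,\sqrt3-1]$ the second derivatives of $Q_0,\ldots,Q_3$ are at
most $1.2$, $1.2$, $6$ and $3$ respectively. So, writing $t=b-0.55$,
Table \ref{t2} implies that
\begin{align*}
Q_0&\ge-0.1203+0.685t,& Q_1&\ge0.151-0.5t,\\
Q_2&\ge0.1419-1.2t,& Q_3&\ge0.1146-0.5t.
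\end{align*}
Insert these bounds in the right hand side of \eqref{QQ} and subtract
$0.0013$. Call the result $F(t,x)$. Then $F\le0$ by Lemma \ref{top}. Now
$F$ is affine in $t$, and $0\le t\le0.2-\frac16x$ by Lemma \ref{region}.
So it is enough to show that $F>0$ at these two values of $t$.

Clearing denominators, and using $x^3\ge0$ and $x^3\ge x^2-\frac14x$
respectively, shows that $\phi\ge0.9-1.33x$ and $\phi\ge0.756-0.9x$.
These give
\begin{align*}
F(0,x)&\ge0.0143-0.059x+0.1146x^2>0,\\
F(0.2-\tfrac16x,x)&\ge0.0539-0.216x+0.222x^2>0,
\end{align*}
where the second line uses $x^3\ge x^2-\frac14x$ again. This is the
required contradiction. Together with \S\ref{s52}, it proves:

\begin{prop} If $\lind(\Si)\le6$ then $K=0$.
\label{Kne0}
\end{prop}

\section{The main results}
\label{s6}

Propositions \ref{K0} and \ref{Kne0} and Example \ref{ex} give our first
main result.

\begin{thm} Let $z:\Si\to{\cal S}^5$ be a minimal Legendrian immersion of
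a compact, connected surface without boundary. Then exactly one of the
following holds.
\begin{itemize}
\item[{\rm(i)}] $z$ embeds $\Si$ as a great sphere, and $\lind(\Si)=3$.
\item[{\rm(ii)}] $z$ embeds $\Si$ as a unitary image of the Clifford
torus, and $\lind(\Si)=6$.
\item[{\rm(iii)}] $\lind(\Si)\ge7$.
\end{itemize}
\label{main1}
\end{thm}

From this we deduce the classification of stable cones.

\begin{thm} Let $C$ be an SL cone in $\C^3$ with an isolated singularity
at $0$, and link $\Si$. Then $\lind(\Si)=6$ if and only if $C$ is
unitarily equivalent to $C_{\rm HL}$ or is a union of two transverse SL
planes. The cone $C$ is stable if and only if it is unitarily equivalent
to $C_{\rm HL}$.
\label{main2}
\end{thm}

\begin{proof} The Legendrian index is additive over the components of
$\Si$, so the first part follows from Theorem \ref{main1}. By
\eqref{sind}, a stable cone has $\lind(\Si)=6$ and $m_\Si(2)\le8$. A pair
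of planes has $m_\Si(2)=10$, and $C_{\rm HL}$ is stable by Example
\ref{ex}.
\end{proof}

Finally we apply this to moduli spaces. Let $X$ be a compact SL 3-fold
with conical singularities in an almost Calabi--Yau 3-fold
$(M,J,\omega,\Omega)$, with cones $C_1,\ldots,C_n$ and connected
nonsingular part $X'$. By \cite[Th.~6.10]{Joyc2}, the moduli space of
deformations of $X$ with the same cones is locally the zero set of a
smooth map ${\cal I}_{X'}\to{\cal O}_{X'}$. Here ${\cal I}_{X'}$ is the
image of $H^1_{\rm cs}(X',\R)$ in $H^1(X',\R)$, and
$\dim{\cal O}_{X'}=\sum_i\sind(C_i)$.

One may also let $C_i$ vary in a smooth, $\SU(3)$-invariant family
${\cal C}_i$ of SL cones, as in \cite[\S8.3]{Joyc2}. Then $\sind(C_i)$ is
replaced by $\lind(\Si_i)-6+m_{\Si_i}(2)-\dim{\cal C}_i$. We take the
family to be effectively parametrized, so that its tangent space injects
into the 6-eigenspace of $\De$, and $\dim{\cal C}_i\le m_{\Si_i}(2)$.

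\begin{cor} In the situation above, let $n'$ be the number of $C_i$ which
are not unitarily equivalent to $C_{\rm HL}$, and $n''$ the number of
these which are not pairs of planes.
\begin{itemize}
\item[{\rm(a)}] With the cones fixed, $\dim{\cal O}_{X'}\ge n'$, and
${\cal O}_{X'}=0$ if and only if $n'=0$.
\item[{\rm(b)}] If the cones vary in any families ${\cal C}_i$, then
$\dim{\cal O}_{X'}\ge n''$.
\item[{\rm(c)}] If $n'>\dim{\cal I}_{X'}$, there are K\"ahler forms
arbitrarily close to $\omega$ in its K\"ahler class for which the moduli
space with fixed cones is empty near $X$.
\end{itemize}
\end{cor}

\begin{proof} Parts (a) and (b) follow from Theorem \ref{main2}. By
\cite[Th.~9.1 \& Cor.~9.2]{Joyc2}, there are arbitrarily small
perturbations of $\omega$ in its class for which the moduli space near
$X$ is a manifold of dimension $\dim{\cal I}_{X'}-\dim{\cal O}_{X'}$. In
(c) this is negative.
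\end{proof}

Two questions remain. We have not determined the cones of small positive
stability index, which are also relevant to SL fibrations. And we do not
know whether $C_{\rm HL}$ and Ohnita's four examples are the only stable
SL cones in any dimension.

\end{document}
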